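\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb}
\usepackage{enumerate}
\usepackage[top=1.1in, bottom=1in, left=1in, right=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{const}[thm]{Construction}
\newtheorem{eg}[thm]{Example}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\im}{im}

\title{Monodromy of swappable stops and Zoll metrics on exotic spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

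\begin{document}

\begin{abstract}
We study the monodromy of a swappable stop as a diffeomorphism, rather than as an autoequivalence of a Fukaya category. For the cosphere fiber of an odd-dimensional homotopy sphere $\Sigma$, we show that the monodromy of every swap represents $2[\Sigma]$ in the Kervaire--Milnor group. This is exact in dimension seven, and holds up to an element of order dividing four in general. The main step is a vanishing theorem for a signature, which allows Legendrian isotopies to detect spheres that bound parallelizable manifolds.

It follows that an odd-dimensional homotopy sphere with a Zoll metric has order dividing eight. There is no Zoll metric on $26$ of the $27$ exotic $7$-spheres, or on the Milnor sphere of any dimension $4k-1\ge7$.
\end{abstract}

\maketitle

\section{Introduction}\label{ch:intro}

This paper is about two questions, one Riemannian and one symplectic, which turn out to have a common answer.

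The first asks which manifolds carry a \emph{Zoll metric}, that is, a metric whose geodesics are all simple closed curves of the same length. The known restrictions come from algebraic topology, and they do not distinguish an exotic sphere from a standard one.

The second asks how much of the \emph{monodromy} of a swappable stop is determined by the stop. Sylvan \cite{Sylvan} showed that the induced autoequivalence of the wrapped Fukaya category is determined completely. We will ask the same question about the underlying diffeomorphism, for the cosphere fiber of a homotopy sphere.

\subsection{Zoll metrics}
Our obstruction uses only the geodesics through one point.

\begin{defn}
A Riemannian or Finsler metric is \emph{Zoll at $p$} if there is some $\ell>0$ such that every unit speed geodesic starting at $p$ is periodic of period $\ell$, and avoids $p$ at all times $0<t<\ell$.
\end{defn}

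Bott and Samelson \cite{Bott,Samelson} proved that the universal cover of such a Riemannian manifold has the cohomology ring of a compact rank one symmetric space. Frauenfelder--Labrousse--Schlenk \cite{FLS} and Dahinden \cite{Dahinden} extended this to Reeb flows and positive Legendrian isotopies, and in that form it constrains swappable cosphere fibers \cite[Theorem 1.2]{Sylvan}.

Whether an exotic sphere can be Zoll is an old problem, see \cite{Besse}, and to my knowledge no exotic sphere had been excluded. Two constructions in \cite[Appendix C]{Besse} show that the problem is delicate. Weinstein observed that every twisted sphere has a metric in which all geodesics from one point come back at the same time, though perhaps in the wrong direction. B\'erard-Bergery found an exotic $10$-sphere which is Zoll at a point.

Write $\Theta_n$ for the group of homotopy $n$-spheres, and $bP_{n+1}\subset\Theta_n$ for those which bound parallelizable manifolds. For $n\ge7$, set
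\[
e_n=\begin{cases}1&n=7\\4&n\equiv1\pmod4\\2&\text{otherwise.}\end{cases}
\]

\begin{thm}\label{thm:zoll}
Let $\Sigma$ be a homotopy sphere of odd dimension $n\ge7$. If $\Sigma$ has a Riemannian or Finsler metric which is Zoll at some point, then $2e_n[\Sigma]=0$ in $\Theta_n$.
\end{thm}

\begin{eg}
Since $\Theta_7=\Z/28$, at most one of the $27$ oriented exotic $7$-spheres has a Zoll metric. The Gromoll--Meyer sphere has none, although Dur\'an \cite{Duran} gave it an explicit metric in which the geodesics from a point all return simultaneously.

For every $k\ge2$, the group $bP_{4k}$ is cyclic of order at least $28$, and at most four of its elements can be Zoll. The Milnor sphere, which generates it, is never one of them. Since $\Theta_{13}=\Z/3$, no exotic $13$-sphere is Zoll.
\end{eg}

\subsection{The monodromy of a swap}
Let $\Lambda$ be a closed Legendrian in a cooriented contact manifold, and let $j^\pm$ be the embeddings of $\Lambda$ obtained by a short positive or negative Reeb flow.

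\begin{defn}[cf. \cite{Sylvan}]
A \emph{swap} of $\Lambda$ is a path of Legendrian embeddings in the complement of $\Lambda$, from $j^+$ to $j^-\circ h$ for some $h\in\Diff(\Lambda)$. We call $h$ its \emph{monodromy}.
\end{defn}

By \cite[Theorem 1.3]{Sylvan}, a swap of a stop in the boundary of a Liouville manifold makes the Orlov functor spherical, and its monodromy acts on the Fukaya category of the stop as the shifted dual cotwist. The action is therefore the same for all swaps. When $\Lambda$ is a sphere this says little about $h$, because the wrapped Fukaya category of $T^*\Lambda$ only sees the homotopy class of $h$. The isotopy class is an element $[h]$ of $\pi_0\Diff^+(S^{n-1})\cong\Theta_n$, and we show that it too is essentially independent of the swap.

\begin{thm}\label{thm:swap}
Let $\Sigma$ be a homotopy sphere of odd dimension $n\ge7$, and let $h$ be the monodromy of any swap of a cosphere fiber $S_p^*\Sigma\subset S^*\Sigma$. Then
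\[
e_n\bigl([h]-2[\Sigma]\bigr)=0.
\]
In particular, when $n=7$ the monodromy is independent of the swap up to isotopy, and it is isotopic to the identity if and only if $2[\Sigma]=0$.
\end{thm}

A metric which is Zoll at $p$ gives a swap with $h=\mathrm{id}$, so Theorem \ref{thm:swap} implies Theorem \ref{thm:zoll}. Two swaps differ by a Legendrian loop in a $1$-jet space, and the real content of the paper is the following statement about such loops.

\begin{thm}\label{thm:loop}
Let $n\ge7$, and let $j_t\colon S^{n-1}\to J^1S^{n-1}$ be a path of Legendrian embeddings such that $j_0$ is the zero section and $j_1=j_0\circ h$. Then $e_n[h]=0$.
\end{thm}

Symplectic methods have detected exotic spheres since the work of Abouzaid \cite{Abouzaid}. See also Ekholm--Smith \cite{ES} and, for exotic parametrizations, Dimitroglou Rizell--Evans \cite{DRE} and Ekholm--Kragh--Smith \cite{EKS}. The method of those papers is to construct a parallelizable manifold with prescribed boundary, so it gives information modulo $bP_{n+1}$. Our first step, that $2[h]\in bP_{n+1}$, belongs to this tradition. Its factor of two is the one found by B\"okstedt--Waldhausen \cite{BW}, and by Abouzaid--\'Alvarez-Gavela--Courte--Kragh \cite{AACK} for the normal invariant of a nearby Lagrangian, though we give a direct proof. In dimension seven this step is empty, because $\Theta_7=bP_8$.

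What is new is that we compute the signature of the bounding manifold. We do so with the difference function and its duality, which are standard tools in the theory of generating functions \cite{Viterbo,EG,ST}. Embeddedness of the $j_t$ forces a certain homology group to vanish, and this produces a half-dimensional isotropic subspace for the intersection form.

Our results leave part of the classical problem open. They say nothing about Zoll metrics in even dimensions, or on the spheres of order dividing $2e_n$. They also use that geodesics do not pass through $p$ early, so they do not cover metrics whose closed geodesics have self-intersections at every point. In dimension seven, Theorem \ref{thm:swap} shows that monodromy alone can do no better.

\begin{question}
Does the exotic $7$-sphere of order two have a Riemannian Zoll metric?
\end{question}

\subsection{Outline of the paper}
Section \ref{ch:loops} lifts Legendrian loops to paths of generating functions and collects the results we quote. In Section \ref{ch:signature} we prove that the signature vanishes when the lifted path is closed.

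A lift need not be closed, and Section \ref{ch:closing} gets around this. We construct a bounding manifold for the square of the monodromy, and then compute its signature by passing to an iterate whose lift does close up. This proves Theorem \ref{thm:loop}. Theorems \ref{thm:swap} and \ref{thm:zoll} are deduced in Section \ref{ch:swaps}.

\section{Legendrian loops}\label{ch:loops}

Throughout, $n\ge7$ and $B=S^{n-1}$. Families are smooth and are parametrized by compact manifolds.

\subsection{Homotopy spheres}
We use the following classical facts \cite{KM,Cerf}.
\begin{itemize}
\item The map $h\mapsto[h]=[D^n\cup_hD^n]$ is an isomorphism $\pi_0\Diff^+(B)\to\Theta_n$. Conjugating $h$ by an orientation reversing diffeomorphism changes the sign of $[h]$.
\item The group $bP_{n+1}$ is zero for $n$ even, and has order at most two for $n\equiv1\pmod4$.
\item For $n\equiv3\pmod 4$, a homotopy sphere which bounds a stably parallelizable manifold of signature zero is standard.
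\end{itemize}

\begin{lemma}\label{lem:surgery}
Suppose the mapping torus of $h\in\Diff^+(B)$ bounds a compact stably parallelizable manifold $W$. Then $[h]\in bP_{n+1}$. If moreover $n\equiv3\pmod4$ and $\sign W=0$, then $[h]=0$.
\end{lemma}
\begin{proof}
Isotope $h$ to be supported in a disk. Its mapping torus is then the connected sum of $B\times S^1$ with a homotopy sphere representing $\pm[h]$. Attach a $2$-handle to $W$ along $\{b\}\times S^1$, framed so that the stable parallelization extends. For either framing, surgery on this circle turns $B\times S^1$ into $S^n$. The new boundary therefore represents $\pm[h]$, and the signature has not changed.
\end{proof}

\subsection{Generating functions}
Write points of $\R^N=\R^k\times\R^l$ as $v=(v_-,v_+)$, and set
\[
Q(v)=|v_+|^2-|v_-|^2,\qquad Y_0=-\tfrac12\nabla Q=(v_-,-v_+).
\]
We use the same letters for all $k$ and $l$, which we take to be even and positive. A \emph{box} is a set $\{|v_-|\le\rho,\ |v_+|\le\rho\}$.

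For $X$ compact, a function $S\colon X\times\R^N\to\R$ is \emph{quadratic at infinity} if $\partial_v(S-Q)$ is bounded, and all our functions will be of this type. Replacing $S$ by $Q+\chi(v/\rho)(S-Q)$, for a bump function $\chi$ and large $\rho$, changes nothing near the fiberwise critical points and creates no new ones. We call this \emph{cutting off}. It lets us assume that $S=Q$ outside a box whenever convenient.

We say $S$ is \emph{regular} if $\partial_vS$ is transverse to zero. Its \emph{critical locus} $C(S)=\{\partial_vS=0\}$ then has the Legendrian immersion
\[
C(S)\to J^1X,\qquad(x,v)\mapsto(x,\partial_xS,S),
\]
and $S$ \emph{generates} $\Lambda$ if this is an embedding with image $\Lambda$.

If a family of vector fields $V=(V_-,V_+)$ on $\R^N$ is transverse to zero, we give its zero set the normal framing determined by the derivative of $(V_-,-V_+)$. This convention gives $Y_0$ the identity framing. We frame $C(S)\subset X\times\R^N$ using $V=-\frac12\nabla_vS$.

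The \emph{sum} of two functions is $(S\oplus S')(x,v,v')=S(x,v)+S'(x,v')$, and to \emph{stabilize} is to take the sum with $Q$. If $S'$ generates the zero section, then $S\oplus S'$ generates the same Legendrian as $S$.

Let $\M_{k,l}$ be the space of functions on $\R^N$, quadratic at infinity, with a single critical point, which is nondegenerate and has critical value zero. Let $\M$ be the colimit under stabilization. A generating function for the zero section of $J^1B$ is the same as a family $B\to\M_{k,l}$.

\begin{thm}[Kragh \cite{Kragh}]\label{thm:kragh}
$\M$ is the homotopy fiber of the Hatcher--Waldhausen map $G/O\to\mathcal H$, where $\mathcal H$ is the stable $h$-cobordism space of a point.
\end{thm}

We need three facts about this map. First, $\pi_1\mathcal H=0$ \cite{Cerf}. Second, $\pi_i\mathcal H$ and $\pi_i(G/O)$ vanish rationally unless $4$ divides $i$. For $\mathcal H$ this is the computation of Farrell--Hsiang \cite{FH}, see also \cite{WJR}. Third, the map is $8$-connected at the prime $2$, by a theorem of Rognes \cite{Rognes}. The long exact sequence of Theorem \ref{thm:kragh} now gives the following.

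\begin{cor}\label{cor:M}
$\M$ is connected. If $n\equiv3\pmod4$, every element of $\pi_{n-1}\M$ has finite order. Every element of $\pi_6\M$ has odd order.\qed
\end{cor}

The sum $\oplus$ induces the group law on $\pi_{n-1}\M$. This is the Eckmann--Hilton argument, since $Q$ is a two-sided unit up to permutations of coordinates that lie in the connected group $SO(k)\times SO(l)$. Thus if $R\colon B\to\M$ represents a class killed by $j$, then $R^{\oplus j}$ is homotopic to $Q$ after stabilization.

\subsection{Lifts and fillings}
A \emph{Legendrian loop} $\gamma$ is a path $j_t$ as in Theorem \ref{thm:loop}, and $h$ is its \emph{monodromy}. Projecting to $B$ shows that $h$ is homotopic to the identity, so it preserves orientation. We allow ourselves to reparametrize time and to insert pauses.

\begin{defn}
A \emph{lift} of $\gamma$ is a family $S_t\colon B\times\R^N\to\R$ such that $S_0=Q$ and $S_t$ generates the image of $j_t$. Its \emph{end} is $S_1\colon B\to\M_{k,l}$. The lift is \emph{normalized} if $S_1=Q$ near $v=0$, and \emph{closed} if $S_1=Q$.
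\end{defn}

Lifts exist by the theorem of Chaperon and Chekanov \cite{Chaperon,Chekanov}, see also \cite{EG}. This states that any Legendrian isotopy starting at the zero section of the $1$-jet space of a closed manifold is generated by a path of functions, quadratic at infinity, starting at some $Q$. A lift can be stabilized, and it can be prolonged by any homotopy of its end in $\M_{k,l}$.

\begin{const}\label{const:concat}
Let $S_t$ and $S_t'$ be lifts of $\gamma$ and $\gamma'$, with ends $R$ and $R'$. The path $S_t\oplus Q$ followed by $R\oplus S'_t$ is a lift of the concatenation $\gamma\gamma'$, with end $R\oplus R'$.

Let $\bar\gamma$ be the image of $\gamma$ under the involution $(x,y,z)\mapsto(x,-y,-z)$ of $J^1B$. It has the same monodromy as $\gamma$. After interchanging $v_-$ and $v_+$, the path $-S_t$ is a lift of $\bar\gamma$ with end $-R$.
\end{const}

Given a normalized lift, make it independent of $t$ near $t=0$ and $t=1$. There its critical locus is $B\times\{0\}$, with the identity framing. The critical loci of the $S_t$ therefore close up to a normally framed submanifold
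\[
T\subset B\times S^1\times\R^N.
\]
The embeddings $j_t$ identify $T$ with the mapping torus of $h$, and we call it the \emph{framed mapping torus} of the lift.

A \emph{filling} of $T$ is a compact normally framed submanifold $W\subset B\times D^2\times\R^N$ whose framed boundary is $T$. Fillings are stably parallelizable, and we orient them by their framings.

\begin{lemma}\label{lem:unique}
For $n\equiv3\pmod4$, all fillings of $T$ have the same signature.
\end{lemma}
\begin{proof}
Two fillings glue to a closed normally framed submanifold of $B\times S^2\times\R^N$. This is stably parallelizable, so its signature is zero by Hirzebruch's theorem. Now apply Novikov additivity.
\end{proof}

This signature is unchanged by stabilization and by framed isotopy of $T$.

\section{The signature of a filling}\label{ch:signature}

In this section $n=2m-1$ with $m\ge4$ even, and homology has real coefficients. We will prove the following.

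\begin{prop}\label{prop:signature}
The framed mapping torus of a closed lift has a filling of signature zero.
\end{prop}

\subsection{The difference function}
Let $S_t$, $t\in S^1$, be a closed lift, cut off to equal $Q$ outside a box. Put $M=B\times D^2$, and extend $S_t$ to a function $S$ on $M\times\R^N$ which equals $Q$ outside the box and is independent of the radial coordinate near $\partial M$.

After a generic perturbation away from $\partial M$, the function $S$ is regular and $C(S)\to J^1M$ is injective. Indeed, both properties already hold near $\partial M$. Elsewhere they follow from multijet transversality, since a double point imposes $2N+\dim M+1$ conditions on a point of $M\times\R^N\times\R^N$. Then $W=C(S)$ is a filling of $T$, of dimension $2m$.

To use Poincar\'e duality, we compactify the fibers. Choose $c$ so that $|S|$ and $|Q|$ are less than $c/3$ on the box, and let $F=S^k\times S^l\supset\R^k\times\R^l$. Outside the box, replace $Q$ by $a_+(v_+)-a_-(v_-)$. Here $a_\pm$ equals $|v_\pm|^2$ on a neighborhood of the corresponding factor of the box, and its only other critical point is a nondegenerate maximum, of value $2c$ for $a_+$ and $6c$ for $a_-$. We keep the names $S$ and $Q$ for the resulting functions on $M\times F$. There are three new critical points in each fiber, with values $2c$, $-4c$ and $-6c$, so the critical locus becomes
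\[
\widehat W=W\amalg M\amalg M\amalg M.
\]

On the compact oriented manifold $Z=M\times F\times F$, define
\[
\delta(x,v,v')=S(x,v)-S(x,v'),\qquad\tau(x,v,v')=(x,v',v),
\]
so that $\delta\circ\tau=-\delta$. For $t\in S^1=\partial D^2$, let $\delta_t$ be the restriction of $\delta$ to $B\times\{t\}\times F\times F$. We make two observations.

First, no two fiberwise critical values of $S$ differ by exactly $c$. Hence $\pm c$ are regular values of $\delta$ and of every $\delta_t$. This remains true along the linear homotopy from $S$ to $Q$.

Second, a critical point of $\delta$ on the zero level is a pair of points of $\widehat W$ with the same image in $J^1M$. These points thus form a diagonal copy of $\widehat W$. Writing $v=w+u$ and $v'=w-u$ in local coordinates, we have
\[
\delta=2\langle u,\partial_vS(x,w)\rangle+O(|u|^3).
\]
By regularity, $u$ and $\partial_vS$ are normal coordinates to $\widehat W$. So $\widehat W$ is a Morse--Bott critical manifold of index $N$, with trivial negative bundle. Since every $j_t$ is an embedding, the same description applies to every $\delta_t$. By compactness, there is some $\eps\in(0,c)$ such that neither $\delta$ nor any $\delta_t$ has a nonzero critical value in $[-\eps,\eps]$.

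Put $Z^a=\{\delta\le a\}$. For $a<b$ in $\{\pm\eps,\pm c\}$, write
\[
H_i(a,b)=H_i(Z^b,Z^a),\qquad\bar H_i(a,b)=H_i\bigl(Z^b,Z^a\cup(Z^b\cap\partial Z)\bigr).
\]
Finally, let $r=m+N=\frac12\dim Z$.

\begin{lemma}\label{lem:vanishing}\leavevmode
\begin{enumerate}
\item $H_r(-c,c)=0$.
\item If $a<0<b$, the natural map $H_r(a,b)\to\bar H_r(a,b)$ is an isomorphism.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), the first observation lets us replace $S$ by $Q$. The critical set in $\delta^{-1}[-c,c]$ then consists of four copies of $M$, each of index $N$ and on the zero level. Thus $H_r(-c,c)\cong H_m(M)^{\oplus4}=0$.

For (2), note that $a$ and $b$ are regular values of every $\delta_t$. The pair $(Z^b\cap\partial Z,Z^a\cap\partial Z)$ is therefore a fiber bundle over $S^1$. Since $S_0=Q$, its fiber has homology $H_{*-N}(B)^{\oplus4}$. By the Wang sequence, the homology of the pair lies in degrees $N$, $N+1$, $N+n-1$ and $N+n$. It vanishes in degrees $r$ and $r-1$, and the claim follows from the exact sequence of a triple.
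\end{proof}

\subsection{Duality}
The boundary of $\delta^{-1}[a,b]$ consists of a bottom, a top, and a side contained in $\partial Z$. Poincar\'e--Lefschetz duality pairs homology relative to the bottom with homology relative to the top and the side. Applying $\tau$ to the second factor, we obtain perfect pairings
\begin{equation}\label{pairing}
H_r(a,b)\times\bar H_r(-b,-a)\to\R,\qquad(y,y')\mapsto y\cdot\tau_*y'.
\end{equation}
For $a\le a'$ and $b\le b'$, the natural map $H_r(a,b)\to H_r(a',b')$ is adjoint under \eqref{pairing} to the natural map $\bar H_r(-b',-a')\to\bar H_r(-b,-a)$.

\begin{proof}[Proof of Proposition \ref{prop:signature}]
By Lemma \ref{lem:vanishing}(2), the pairing \eqref{pairing} is a nondegenerate form on $E=H_r(-\eps,\eps)$. The Thom isomorphism gives
\[
E\cong H_m(\widehat W)=H_m(W),
\]
where a cycle in $W$ corresponds to the negative disk bundle over it. The involution $\tau$ fixes $W$ and carries the negative bundle to a positive one. The negative disk bundle over one cycle meets the positive disk bundle over another exactly where the two cycles meet. So our form is the intersection form of $W$, up to a sign on each component. The closed components are stably parallelizable and have signature zero, and only one component has boundary, since $T$ is connected. It therefore suffices to show that $E$ has signature zero.

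Consider the natural maps
\[
H_r(-c,\eps)\xrightarrow{\ \alpha\ }E\xrightarrow{\ \beta\ }H_r(-\eps,c).
\]
They are adjoint to one another, again by Lemma \ref{lem:vanishing}(2), so $(\im\alpha)^\perp=\ker\beta$. Their composition factors through $H_r(-c,c)=0$, so $\im\alpha\subset\ker\beta$. Conversely, $\ker\beta$ is the image of the connecting map $H_{r+1}(\eps,c)\to E$. That map factors through $H_r(Z^\eps)$, and hence through $\alpha$. We conclude that $\im\alpha=(\im\alpha)^\perp$, and a nondegenerate symmetric form with such a subspace has signature zero.
\end{proof}

\begin{cor}\label{cor:order}
Let $n\equiv3\pmod4$. If a Legendrian loop with monodromy $h$ has a lift whose end is killed by $j$ in $\pi_{n-1}\M$, then $j[h]=0$.
\end{cor}
\begin{proof}
By Construction \ref{const:concat}, the $j$-fold iterate of the loop has a lift with null-homotopic end, and hence a closed lift. Apply Proposition \ref{prop:signature} and Lemma \ref{lem:surgery}.
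\end{proof}

\section{Closing up}\label{ch:closing}

Corollary \ref{cor:order} gives no uniform bound on $j$. To obtain one, we will separate the existence of a filling from the computation of its signature. The signature is an integer, so it can be computed after iterating the loop.

\subsection{A normal form}
Write $A=\R^k\times\{0\}\subset\R^N$ for the unstable manifold of $Y_0$.

\begin{lemma}\label{lem:normal}
Let $R$ be a family $B\to\M$. After stabilization, $R\oplus(-R)$ is homotopic to a family $P_b$ for which there is a family of vector fields $Y_b$ such that
\begin{enumerate}[a)]
\item $P_b=Q$ and $Y_b=Y_0$ near the origin and outside a compact set,
\item $dP_b(Y_b)<0$ away from the origin, and
\item $Y_b=Y_0$ along $A$.
\end{enumerate}
\end{lemma}
\begin{proof}
Translate the critical point of $R_b$ to the origin, and cut off. The function $P_b(v,v')=R_b(v)-R_b(v')$ has index equal to the number $k$ of variables of $R_b$. For small $\eta>0$, define
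\[
\iota_b(w)=\bigl(w-\eta\nabla R_b(w),\ w+\eta\nabla R_b(w)\bigr),\qquad w\in\R^k.
\]
The Hessian of $R_b$ is bounded, so
\[
P_b\circ\iota_b=-2\eta|\nabla R_b|^2+O(\eta^2|\nabla R_b|^2).
\]
This is negative away from $0$, and it has a nondegenerate maximum at $0$. Outside a compact set, $\iota_b$ is a linear map onto a maximal negative subspace for $Q$, and this map is independent of $b$. Deform it through such linear maps to an isomorphism onto $A$, and use the result to identify $\R^k$ with $A$. Add positive squares until $l\ge2(k+n)$, and cut off $P_b$. Cutting off sufficiently far away does not change $P_b\circ\iota_b$.

We first normalize near the origin. The derivative $d\iota_b(0)$ trivializes a maximal negative subbundle for the Hessians of the $P_b$. The complementary positive bundle is stably trivial, and hence trivial because $l>n$. Since $[B,O(l)]\to[B,O(N)]$ is onto, we can choose its trivialization so that the resulting map $B\to GL_N$ is homotopic to the constant identity. The parametrized Morse lemma now provides a family of compactly supported diffeomorphisms, isotopic as a family to the identity, after composing with which $P_b=Q$ near $0$. We may take the derivative of the Morse chart on $A$ to be $d\iota_b(0)$, up to a positive definite symmetric matrix. The maps $\iota_b$ then show that
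\begin{equation}\label{spheres}
\text{small and large spheres in $A$ are homotopic in $\{P_b<0\}$, continuously in $b$.}
\end{equation}

Start with $Y_b=-\frac12\nabla P_b$, which satisfies a) and b). Let $u_b\colon A\to\R^N$ be the parametrization of its unstable manifold which is the inclusion near $0$ and carries $Y_0$ to $Y_b$. For large $c$, this manifold meets the level
\[
\{P_b=-c\}=\{Q=-c\}\cong S^{k-1}\times\R^l
\]
in an embedded sphere. The flow retracts $\{P_b<0\}$ onto this level, so by \eqref{spheres} this family of spheres is homotopic to the constant family $S^{k-1}\times\{0\}$. Since $l$ is large, a generic homotopy is a family of isotopies. Realize these by adding to $Y_b$ a field tangent to the levels, supported in a compact part of $\{Q\le-c\}$. After also adjusting the speed of $Y_b$ there, $u_b$ is the inclusion outside a compact set.

By general position again, the family $u_b$ is isotopic to the inclusion of $A$, relative to neighborhoods of $0$ and of infinity. Extend this to a family of ambient isotopies with compact support away from $0$, and pull back $P_b$ and $Y_b$. This achieves c) and preserves a) and b).
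\end{proof}

\subsection{Secants}
The next argument replaces a vector field by the secants of its flow, as in Hopf's proof of the Umlaufsatz. The intermediate fields are not gradients, so it produces a filling without telling us its signature.

\begin{prop}\label{prop:filling}
If the end of a lift is a family $P_b$ as in Lemma \ref{lem:normal}, then its framed mapping torus has a filling.
\end{prop}
\begin{proof}
Cut off the lift $S_t$, and choose a box $D$ of radius $\rho$ whose interior contains the supports of all $S_t-Q$ and $Y_b-Y_0$. Call a vector field $V$ on $D$ \emph{hyperbolic} if
\[
\langle V_-,v_-\rangle>0\ \text{ where }|v_-|=\rho,\qquad\langle V_+,v_+\rangle<0\ \text{ where }|v_+|=\rho.
\]
Hyperbolic fields have no zeros on $\partial D$, and they form a convex set. A family of them over $B\times S^1$ thus extends over $B\times D^2$. If the family is transverse to zero, the zero set of a generic extension is a filling of its zero set.

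The fields $-\frac12\nabla_vS_t$ are hyperbolic and cut out $T$. It therefore suffices to join $-\frac12\nabla P_b$ to $Y_0$ through families of hyperbolic fields which vanish only at the origin, and which near the origin have the form $(\lambda_-v_-,-\lambda_+v_+)$ with $\lambda_\pm>0$. We do this in four steps.

Let $\psi^s=(\psi^s_-,\psi^s_+)$ be the flow of $Y_b$. For $v\in D$ and $s>0$ we have $|\psi^s_+(v)|<\rho$, and if $|v_-|=\rho$ then $\psi^s_-(v)=e^sv_-$. These facts show that all the fields below are hyperbolic, and that an orbit which leaves $D$ does not return. The required form near the origin follows from a). It remains to check in each step that there are no other zeros.

\emph{Step 1.} Interpolate linearly from $-\frac12\nabla P_b$ to $Y_b$. These fields strictly decrease $P_b$ away from $0$.

\emph{Step 2.} Follow the fields $(\psi^s(v)-v)/s$ from $s=0$ to a large value of $s$, and then rescale to $\psi^s(v)-v$. By b), the only fixed point of $\psi^s$ is $0$.

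\emph{Step 3.} With $s$ fixed, follow
\[
\bigl(\psi^s_-(v)-v_-,\ \theta\,\psi^s_+(v)-v_+\bigr)
\]
from $\theta=1$ to $\theta=0$. Suppose $v\in D$ is a zero. Then $\psi^s(v)\in D$, so the orbit segment from $v$ to $\psi^s(v)$ lies in $D$. By compactness, as $s\to\infty$ such segments begin arbitrarily close to the part of the stable manifold in $D$, and end arbitrarily close to the unstable manifold, uniformly in $b$. The unstable manifold is $A$, by c). Thus $\psi_+^s(v)$ is small, and so is $v_+=\theta\psi^s_+(v)$. The point $v$ is now close to both the stable and the unstable manifold, so it is close to $0$. So is $\psi^s(v)=(v_-,\psi_+^s(v))$. It follows that $P_b$ is nearly zero along the whole segment, which therefore cannot leave the neighborhood of $0$ where $Y_b=Y_0$. There $\psi^s(v)=(e^sv_-,e^{-s}v_+)$, and so $v=0$.

\emph{Step 4.} Follow
\[
\bigl(\psi^s_-(v_-,\theta v_+)-v_-,\ -v_+\bigr)
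\]
from $\theta=1$ to $\theta=0$. A zero must lie on $A$, where c) shows that the first component is $(e^s-1)v_-$. We arrive at the linear field $((e^s-1)v_-,-v_+)$, and interpolate linearly to $Y_0$.
\end{proof}

\subsection{Iteration}

\begin{prop}\label{prop:iterate}
Let $n\equiv3\pmod4$. Every filling of the framed mapping torus of a normalized lift has signature zero.
\end{prop}
\begin{proof}
Let $\gamma$ be the loop, $P$ the end of the lift, $T$ its framed mapping torus, and $W$ a filling. Construction \ref{const:concat} gives a normalized lift of $\gamma^j$ with end $P^{\oplus j}$. Call its framed mapping torus $T_j$.

We claim that $T_j$ has a filling of signature $j\cdot\sign W$. Since $P=Q$ near the origin, $T_j$ consists of $j$ stabilized copies of $T$, cut open and joined in a cycle, with the $i$th copy lying in the $i$th block of $(\R^N)^j$. Rotating the $i$th block to the first is a framed isotopy of the $i$th copy. It fixes the two ends, which lie at the origin and carry the identity framing. So we may assume that all copies lie in the first block. We can then fill $T_j$ by attaching $j$ copies of $W$ to $B\times D^2\times\{0\}$ along copies of $B\times[0,1]$. With $m=(n+1)/2$, the sphere $B$ has no homology in degrees $m$ and $m-1$. The intersection form of this filling is therefore the direct sum of $j$ copies of that of $W$, which proves the claim.

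By Corollary \ref{cor:M}, there is some $j\ge1$ and, after stabilization, a homotopy $K$ from $P^{\oplus j}$ to $Q$ in some $\M_{k,l}$. Prolonging by $K$ gives a closed lift of $\gamma^j$. Its framed mapping torus is obtained from $T_j$ by inserting a cylinder, namely the graph of the critical points of $K$, framed by their Hessians. These Hessians define a map from $B\times[0,1]$ to the space of nondegenerate quadratic forms of index $k$, constant on the boundary. That space is homotopy equivalent to a Grassmannian, so stably the map is classified by an element of
\[
\widetilde{KO}(S^1\vee S^n)=\Z/2,
\]
where we use $n\equiv3\pmod4$. Replacing $j$ by $2j$ and $K$ by $K\oplus K$, and stabilizing, we may assume that it is null-homotopic relative to the boundary. The inserted cylinder is then framed isotopic to the standard one, relative to its ends.

Proposition \ref{prop:signature} now gives a filling of a stabilization of $T_j$ with signature zero. By Lemma \ref{lem:unique}, $j\cdot\sign W=0$.
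\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loop}]
Let $\gamma$ be a Legendrian loop with monodromy $h$, and choose a lift with end $R$. By Construction \ref{const:concat}, the loop $\gamma\bar\gamma$ has monodromy $h^2$, and has a lift with end $R\oplus(-R)$. Prolong this lift by the homotopy of Lemma \ref{lem:normal}. The result is normalized, and by Proposition \ref{prop:filling} its framed mapping torus has a filling $W$. Lemma \ref{lem:surgery} gives
\[
2[h]\in bP_{n+1}.
\]
This proves the theorem when $n$ is even or $n\equiv1\pmod4$.

If $n\equiv3\pmod4$, then $\sign W=0$ by Proposition \ref{prop:iterate}, so Lemma \ref{lem:surgery} gives $2[h]=0$. Finally, if $n=7$ then $R$ has odd order by Corollary \ref{cor:M}. Corollary \ref{cor:order} shows that $[h]$ has odd order as well, and hence $[h]=0$.
\end{proof}

\begin{rmk}
A Hamiltonian isotopy of $T^*B$ which returns the zero section to itself lifts to a Legendrian loop, after a translation in the Reeb direction. So no Hamiltonian isotopy of $T^*S^6$ reparametrizes the zero section by an exotic diffeomorphism. The same holds for the diffeomorphism of $S^{4k-2}$ which gives the Milnor sphere, for every $k\ge2$.
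\end{rmk}

\section{Swaps of cosphere fibers}\label{ch:swaps}

Let $\Sigma$ be a homotopy sphere of odd dimension $n\ge7$, and let $\Lambda=S_p^*\Sigma$. Any two contact forms on $S^*\Sigma$ are joined by a linear path. Their short Reeb pushoffs of $\Lambda$ are therefore isotopic, as parametrized Legendrians, in the complement of $\Lambda$. This lets us compare swaps defined using different forms.

\subsection{The standard swap}
We recall Weinstein's metric \cite[Appendix C]{Besse}. Write $\Sigma=D^n\cup_fD^n$ with $f\in\Diff^+(B)$, so that $[\Sigma]=[f]$, and arrange that $p$ is the center of the first disk. Let $q$ be the center of the second. On $\Sigma\setminus\{p,q\}=(0,1)\times B$, choose a metric $dr^2+g_r$ with
\[
g_r=r^2g_B\ \text{ near }r=0,\qquad g_r=(1-r)^2f^*g_B\ \text{ near }r=1,
\]
where $g_B$ is the round metric. This extends to a metric on $\Sigma$, flat near $p$ and $q$, in which the radial curves are geodesics.

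Every geodesic from $p$ passes through $q$ at time $1$ and first returns to $p$ at time $2$. The geodesic flow thus defines a swap of $\Lambda$, which we call \emph{standard}.

\begin{lemma}\label{lem:standard}
The monodromy $h_0$ of the standard swap satisfies $[h_0]=2[\Sigma]$.
\end{lemma}
\begin{proof}
Let $a$ be the antipodal map of $B$. The geodesic with initial direction $u$ approaches $q$ along the ray through $f(u)$, and leaves along the ray through $af(u)$. It therefore approaches $p$ along the ray through $f^{-1}af(u)$, and arrives with the opposite vector as its velocity. Hence
\[
h_0=(af^{-1}a)\circ f.
\]
Since $n$ is odd, $a$ reverses the orientation of $B$, and so $[af^{-1}a]=-[f^{-1}]=[f]$.
\end{proof}

\subsection{Comparing swaps}

\begin{proof}[Proof of Theorem \ref{thm:swap}]
The complement of $\Lambda$ is $S^*(\Sigma\setminus p)$, and $\Sigma\setminus p$ is diffeomorphic to $\R^n$ with $q$ at the origin. The hodograph contactomorphism
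\[
S^*\R^n\to J^1B,\qquad(x,u)\mapsto\bigl(u,\ x-\langle x,u\rangle u,\ \langle x,u\rangle\bigr)
\]
identifies this complement with $J^1B$, and takes $S_q^*\Sigma$ to the zero section.

Given a swap with monodromy $h$, follow it from $j^+$ to $j^-\circ h$, and then run the standard swap backwards. We obtain a path of Legendrian embeddings in $J^1B$ from $j^+$ to $j^+\circ h_0^{-1}h$. The first half of the standard swap is a Legendrian isotopy from the image of $j^+$ to the zero section. Conjugating our path by this isotopy gives a Legendrian loop whose monodromy is conjugate to $h_0^{-1}h$. In particular $h$ preserves orientation. Theorem \ref{thm:loop} gives $e_n([h]-[h_0])=0$, and we conclude by Lemma \ref{lem:standard}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:zoll}]
The geodesic flow $\phi_t$ of a Riemannian or Finsler metric is a Reeb flow on $S^*\Sigma$. Suppose the metric is Zoll at $p$, with period $\ell$. For small $\eps>0$, the embeddings $\phi_t|_\Lambda$ with $\eps\le t\le\ell-\eps$ avoid $\Lambda$, and $\phi_{\ell-\eps}|_\Lambda=\phi_{-\eps}|_\Lambda$. They form a swap whose monodromy is the identity, so $2e_n[\Sigma]=0$ by Theorem \ref{thm:swap}.
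\end{proof}

\end{document}
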